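\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{propdefn}[thm]{Proposition and Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Scrollar Syzygies of Petri Curves]{Scrollar Syzygies of Petri Curves of even Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

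\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the last space of linear syzygies of a complex canonical
curve $C\subset\PP^{g-1}$ of even genus $g=2k\ge4$.

We count the quadrics containing $C$ as $0$-th syzygies. A pencil of degree
$g-p-1$ on $C$ gives $p$-th syzygies that involve only $p+2$ linear forms
\cite[Appendix]{Green}, \cite{Schreyer}. Such syzygies are called scrollar. For
general curves they were the subject of two conjectures.

\begin{conj}[Green]
A general canonical curve of genus $g$ has no linear $p$-th syzygies for
$p\ge\frac{g-3}{2}$.
\end{conj}

\begin{conj}[Geometric Syzygy Conjecture]
Every linear syzygy of a general canonical curve is a sum of scrollar ones.
\end{conj}

The first was proved by Voisin \cite{V1}, \cite{V2}. Later proofs are
\cite{AFPRW}, \cite{KSecant} and, in even genus, \cite{Rathmann}. The case $p=0$
of the second is due to \cite{AM}, \cite{GreenQuadrics}. Von Bothmer \cite{vB}
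treated the case $g=2k$, $p=k-2$ for general hyperplane sections of $K3$ surfaces
of Picard rank one. Kemeny proved this case in another way \cite{KEven},
\cite{KSecant}, and deduced the whole conjecture from it \cite{KRank}. For
positive characteristic see \cite{Wei}, \cite{KW}.

The arguments of von Bothmer and Kemeny take place on the $K3$ surface, use its
Lazarsfeld--Mukai bundle $E$, and have three steps. Voisin's theorem gives the
dimension of the space of $(k-2)$-nd syzygies. Next $\Sym^{k-2}H^0(E)$ is embedded
in this space, by the free resolution of a Grassmannian in \cite{vB} and by
cohomology on a blow-up of the product of the surface with $\PP^{k+1}$ in
\cite{KSecant}. Finally another cohomology calculation shows that the pencils on
$C$ span $\Sym^{k-2}H^0(E)$.

We give a proof that stays on the curve and needs none of these steps.

\begin{thm*}
Let $C$ be a curve of genus $2k\ge4$ that satisfies Petri's condition, for example
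a general hyperplane section of a $K3$ surface whose Picard group is generated by
$C$. Then the space of $(k-2)$-nd linear syzygies of $C$ has a basis of
$\binom{2k-1}{k-2}$ scrollar syzygies.
\end{thm*}

Voisin's theorem is not an input. Green's conjecture for these curves follows
from the result by Riemann--Roch (Corollary \ref{green}).

Here is the argument. Let $K$ be the canonical bundle and $V=H^0(K)$. The curve
has $\frac1{k+1}\binom{2k}{k}$ pencils $A$ of degree $k+1$. From them we build two
objects:
\begin{itemize}
\item[(1)] A decomposition
\[
   \Lambda^kV\cong\bigoplus_A\Sym^kH^0(A).
\]
It holds because the summands are orthogonal for the wedge product and their
dimensions add up correctly.
\item[(2)] A vector bundle $F$ on $C$, defined by an exact sequence
\[
   0\to F\to\Lambda^{k-1}M\otimes K\to\bigoplus_AA^{k}\to0,
\]
where $M$ is the kernel of $V\otimes\sO_C\to K$. It has degree $0$.
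\end{itemize}
Every $(k-2)$-nd syzygy is a section of $F$, because an endomorphism of $\CC^k$
with $k+1$ eigenvectors in general position is a scalar. By (1) the scrollar
syzygies generate the fibers of $F$. A globally generated bundle of degree $0$ is
trivial, so they span all its sections.

Some ingredients have predecessors. The description of syzygies by $M$ and the
formula for scrollar syzygies are standard, and Hirschowitz and Ramanan
\cite[\S5]{HR} use a single pencil to produce sections of an exterior power of
$M^*$. The decomposition (1) is a counterpart on the curve of Voisin's isomorphism
$\Sym^kH^0(E)\cong\Lambda^{k+1}H^0(\det E)$ on the surface \cite{V1}.
Configurations of $k+1$ points spanning a $\PP^{k-1}$ are central to \cite{V1},
\cite{KSecant} and \cite{Rathmann}, and the closest relative of our
Proposition \ref{sections} is \cite[Prop.~4.3]{Rathmann}. We have not found the
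decomposition (1) or the bundle $F$ in the literature.

\section{Syzygies as Sections}

Let $C\subset\PP^{g-1}$ be a smooth canonical curve, $V=H^0(K)$, and
$I_2\subset\Sym^2V$ the space of quadrics containing $C$. The Koszul differential
on $\Lambda V\otimes\Sym V$ is
\[
  \partial(v_1\wedge\dots\wedge v_q\otimes f)
  =\sum_i(-1)^{i-1}v_1\wedge\dots\wedge\widehat{v_i}\wedge\dots\wedge v_q\otimes v_if .
\]

\begin{defn}
The space of (linear) $p$-th syzygies of $C$ is
\[
   V_p=\{\sigma\in\Lambda^pV\otimes I_2 \mid \partial\sigma=0\}.
\]
For $p\ge1$ the rank of $\sigma$ is the dimension of the smallest subspace
$L\subset V$ with $\sigma\in\Lambda^pL\otimes I_2$, and $\sigma$ is scrollar if
its rank is $p+2$. A $0$-th syzygy is scrollar if it is a nonzero $2\times2$
determinant of linear forms.
\end{defn}

\begin{rem}
$V_p=K_{p+1,1}(C,K)$ is the $p$-th space in the linear strand of the minimal free
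resolution of the ideal of $C$ \cite{Green}. The rank is the number of independent
linear forms in the image of $\sigma$ under the differential of that resolution,
which is the definition used in \cite{vB}. See \cite[\S1]{KRank} for this
translation.
\end{rem}

We view elements of $\Lambda^qV\otimes\Sym V$ as polynomial maps
$V^*\to\Lambda^qV$. Then
\[
   (\partial\gamma)(e)=\iota_e\bigl(\gamma(e)\bigr),
\]
where $\iota_e$ is contraction with $e\in V^*$. For $x\in C$ we fix a
trivialization of the fiber $K_x$, and let $e_x\in V^*$ be evaluation at $x$. The
hyperplanes $M_x=\ker e_x$ are the fibers of the bundle
\[
   M=\ker(V\otimes\sO_C\to K).
\]
It has rank $g-1$ and determinant $K^{-1}$, hence slope $-2$. Its exterior powers
give a subspace $H^0(\Lambda^{p+1}M\otimes K)$ of $\Lambda^{p+1}V\otimes V$.

To single out one section for each syzygy we use the map
\[
   \tr\colon\Lambda^{p+1}V\otimes V\to\Lambda^{p+2}V,\qquad
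   \beta\otimes v\mapsto\tfrac1{p+2}\,v\wedge\beta .
\]
It satisfies $\tr(\partial\alpha)=\alpha$ for all $\alpha\in\Lambda^{p+2}V$.

\begin{lem}\label{koszul}
Let $Z_p=\{\gamma\in H^0(\Lambda^{p+1}M\otimes K)\mid\tr\gamma=0\}$. Then
\[
   H^0(\Lambda^{p+1}M\otimes K)=\partial(\Lambda^{p+2}V)\oplus Z_p ,
\]
and $\partial\colon Z_p\to V_p$ is an isomorphism.
\end{lem}

\begin{proof}
Let $\gamma\in\Lambda^{p+1}V\otimes V$. Then $\partial\gamma$ lies in
$\Lambda^pV\otimes I_2$ if and only if $\iota_{e_x}\gamma(e_x)=0$ for all $x\in C$.
This says that $\gamma(e_x)\in\Lambda^{p+1}M_x$ for all $x$, that is,
$\gamma\in H^0(\Lambda^{p+1}M\otimes K)$. The Koszul complex of $\Sym V$ is exact
in positive degrees, so $\partial$ maps this space onto $V_p$ with kernel
$\partial(\Lambda^{p+2}V)$. Since $\tr\partial\alpha=\alpha$, the subspace $Z_p$
is a complement of the kernel.
\end{proof}

\section{Pencils of Degree $k+1$}

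\begin{defn}
A smooth projective curve is a Petri curve if the multiplication map
\[
   \mu_A\colon H^0(A)\otimes H^0(K\otimes A^{-1})\to H^0(K)
\]
is injective for every line bundle $A$.
\end{defn}

From now on $C$ is a Petri curve of genus $2k$ with $k\ge2$. By a \emph{pencil} we
mean a line bundle $A$ of degree $k+1$ with $h^0(A)\ge2$, up to isomorphism.

\begin{lem}\label{pencils}
$C$ is not hyperelliptic. Every pencil $A$ is base point free, has $h^0(A)=2$ and
$h^0(K\otimes A^{-1})=k$, and $\mu_A$ is an isomorphism. The number of pencils is
\[
   N=\frac1{k+1}\binom{2k}{k}.
\]
\end{lem}

\begin{proof}
Let $A$ be a line bundle of degree $d\le k+1$ with $h=h^0(A)\ge2$. By
Riemann--Roch $h^0(K\otimes A^{-1})=h+2k-1-d\ge k$. Since $\mu_A$ is injective,
this forces $h=2$ and $d=k+1$, and $\mu_A$ is bijective. In particular no line
bundle of degree $\le k$ has two independent sections. So $C$ is not hyperelliptic
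and pencils have no base points.

The number $N$ is Castelnuovo's. The tangent space of the scheme $W^1_{k+1}(C)$ at
a point $A$ with $h^0(A)=2$ is the annihilator of the image of $\mu_A$
\cite[Ch.~IV, \S4]{ACGH}, so this scheme is finite and reduced. When it is finite,
its length is $\frac{(2k)!}{k!\,(k+1)!}$ \cite[p.~211]{ACGH}.
\end{proof}

For each pencil $A$ we put $U_A=H^0(A)$ and fix a basis $t_1,\dots,t_k$ of
$H^0(K\otimes A^{-1})$. If $s,s'$ is a basis of $U_A$, the $2k$ products $st_i$,
$s't_i$ are a basis of $V$. We define a linear map
$\varphi_A\colon\Sym^kU_A\to\Lambda^kV$ by
\[
   \varphi_A(s_1\cdots s_k)=\frac1{k!}\sum_{\pi\in\mathfrak S_k}
        s_{\pi(1)}t_1\wedge\dots\wedge s_{\pi(k)}t_k .
\]
For $s\ne0$ the element $\varphi_A(s^k)=st_1\wedge\dots\wedge st_k$ generates the
top exterior power of the subspace $s\cdot H^0(K\otimes A^{-1})\subset V$.

\begin{prop}\label{decomposition}
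Let $A$ be a pencil and $0\ne s\in U_A$.
\begin{itemize}
\item[(a)] If $B\ne A$ is another pencil, then
$\varphi_B(f)\wedge\varphi_A(s^k)=0$ for all $f\in\Sym^kU_B$.
\item[(b)] For $f\in\Sym^kU_A$ we have $\varphi_A(f)\wedge\varphi_A(s^k)=0$ if and
only if $s$ divides $f$.
\item[(c)] The maps $\varphi_A$ give an isomorphism
$\bigoplus_A\Sym^kU_A\to\Lambda^kV$.
\end{itemize}
\end{prop}

\begin{proof}
(a) By the base point free pencil trick, the kernel of
$U_A\otimes U_B\to H^0(A\otimes B)$ is $H^0(B\otimes A^{-1})=0$. So
$h^0(A\otimes B)\ge4$. Since $\chi(A\otimes B)=3$, there is a nonzero section $w$
of $K\otimes A^{-1}\otimes B^{-1}$. For $0\ne u\in U_B$ we find
\[
   0\ne suw\in s\cdot H^0(K\otimes A^{-1})\,\cap\,u\cdot H^0(K\otimes B^{-1}).
\]
Therefore $\varphi_B(u^k)\wedge\varphi_A(s^k)=0$. The powers $u^k$ span
$\Sym^kU_B$.

(b) Extend $s$ to a basis $s,s'$, and let $c$ be the coefficient of $s'^k$ in $f$.
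A wedge product with a factor $st_i$ is killed by $\varphi_A(s^k)$. Hence
\[
   \varphi_A(f)\wedge\varphi_A(s^k)
   =c\cdot s't_1\wedge\dots\wedge s't_k\wedge st_1\wedge\dots\wedge st_k ,
\]
and this vanishes only for $c=0$.

(c) If $\sum_A\varphi_A(f_A)=0$, then by (a) and (b) each $f_A$ is divisible by
every nonzero $s\in U_A$, so $f_A=0$. The map is thus injective, and both sides
have dimension $N(k+1)=\binom{2k}{k}$.
\end{proof}

\section{$(k-2)$-nd Syzygies of Rank $k$}

Let $A$ be a pencil and $s,s'$ a basis of $U_A$. We write $l_i=st_i$ and
$m_i=s't_i$, and put
\[
  \gamma_{s,s'}=\sum_i(-1)^{i-1}\,
     l_1\wedge\dots\wedge\widehat{l_i}\wedge\dots\wedge l_k\otimes m_i,
  \qquad
  z_{s,s'}=\gamma_{s,s'}-\partial\varphi_A(s^{k-1}s').
\]

\begin{lem}\label{scrollar}
$z_{s,s'}$ lies in $Z_{k-2}$, and the syzygy $\partial z_{s,s'}\in V_{k-2}$ is
scrollar. If $s'$ vanishes at $x\in C$, then
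\begin{equation}\label{value}
   z_{s,s'}(e_x)=-\iota_{e_x}\varphi_A(s^{k-1}s').
\end{equation}
\end{lem}

\begin{proof}
We have
\[
  \partial z_{s,s'}=\partial\gamma_{s,s'}
  =\sum_{i<j}(-1)^{i+j}\,
    l_1\wedge\dots\widehat{l_i}\dots\widehat{l_j}\dots\wedge l_k
    \otimes(l_im_j-l_jm_i).
\]
The minors $l_im_j-l_jm_i$ vanish on $C$, so $z_{s,s'}$ is a section of
$\Lambda^{k-1}M\otimes K$. They are linearly independent, because the $l_i$ and
$m_i$ form a basis of $V$. For $k\ge3$ the smallest subspace $L$ with
$\partial z_{s,s'}\in\Lambda^{k-2}L\otimes I_2$ is therefore
$\langle l_1,\dots,l_k\rangle$, and the rank is $k$. For $k=2$ the syzygy is a
single minor. In both cases it is scrollar. Moreover
\[
  \tr\gamma_{s,s'}=\frac1k\sum_i
     l_1\wedge\dots\wedge l_{i-1}\wedge m_i\wedge l_{i+1}\wedge\dots\wedge l_k
  =\varphi_A(s^{k-1}s'),
\]
so $\tr z_{s,s'}=0$. If $s'$ vanishes at $x$, then so do all $m_i$. Hence
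$\gamma_{s,s'}(e_x)=0$, which gives \eqref{value}.
\end{proof}

\section{A Vector Bundle of Degree $0$}

Let $Q=\Lambda^{k-1}M\otimes K$. Since $M$ has rank $2k-1$ and determinant
$K^{-1}$, the wedge product identifies $Q$ with $(\Lambda^kM)^*$.

For a pencil $A$ and $x\in C$ let $s_{A,x}\in U_A$ be a nonzero section that
vanishes at $x$. It spans the fiber of the line bundle
$\ker(U_A\otimes\sO_C\to A)\cong A^{-1}$. All products $s_{A,x}t_i$ vanish at $x$,
so
\[
   \omega_{A,x}:=\varphi_A(s_{A,x}^k)\in\Lambda^kM_x .
\]

\begin{propdefn}\label{bundle}
There is an exact sequence of vector bundles
\[
   0\to F\to Q\to\bigoplus_AA^k\to0
\]
in which $F$ has the fibers
\[
   F_x=\{\beta\in\Lambda^{k-1}M_x\mid\beta\wedge\omega_{A,x}=0
         \text{ for all pencils $A$}\}.
\]
$F$ has degree $0$ and rank $\binom{2k-1}{k-2}$.
\end{propdefn}

\begin{proof}
The maps $\varphi_A$ restrict to a map $\bigoplus_AA^{-k}\to\Lambda^kM$, whose
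image at $x$ is spanned by the $\omega_{A,x}$. It is injective on every fiber by
Proposition \ref{decomposition}(c). Its dual is the required surjection.

$Q$ has slope $2k$ and rank $\binom{2k-1}{k-1}=\frac12\binom{2k}{k}$. Consequently
\[
   \deg F=k\binom{2k}{k}-Nk(k+1)=0,\qquad
   \rank F=\binom{2k-1}{k-1}-N=\binom{2k-1}{k-2}.\qedhere
\]
\end{proof}

First we show that all syzygies are sections of $F$.

\begin{prop}\label{sections}
$Z_{k-2}\subset H^0(F)$.
\end{prop}

\begin{proof}
Let $\gamma\in Z_{k-2}$ and let $A$ be a pencil. Take $s\in U_A$ whose divisor of
zeros $D=x_0+\dots+x_k$ is reduced, and write $e_i=e_{x_i}$. All but finitely many
points of $C$ lie on such a divisor. So it is enough to prove
\[
   \gamma(e_i)\wedge\varphi_A(s^k)=0\qquad\text{for } i=0,\dots,k.
\]

Let $L=s\cdot H^0(K\otimes A^{-1})=H^0(K(-D))$, and let $P\subset V^*$ be its
annihilator. Then $P$ has dimension $k$ and contains $e_0,\dots,e_k$. Any $k$ of
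these vectors are a basis of $P$. Indeed $A$ is base point free, so
$h^0(D-x_i)=1$, and Riemann--Roch gives $h^0(K(-D+x_i))=k$.

We denote the projection $V\to V/L=P^*$, and the maps it induces on tensors, by a
bar. Fix a generator $\vol$ of $\Lambda^kP^*$. Since $e\mapsto\iota_e\vol$ is an
isomorphism $P\to\Lambda^{k-1}P^*$, there is an endomorphism $T$ of $P$ with
\[
   \bar\gamma(e)=\iota_{Te}\vol\qquad\text{for all } e\in P .
\]
From $\iota_{e_i}\gamma(e_i)=0$ we get $\iota_{e_i}\iota_{Te_i}\vol=0$, so
$Te_i=\lambda_ie_i$ for some $\lambda_i\in\CC$. Up to a scalar there is only one
relation $\sum c_ie_i=0$, and all $c_i$ are nonzero. Applying $T$ to it shows that
all $\lambda_i$ have the same value $\lambda$. Thus
$\bar\gamma=\lambda\,\partial\vol$, and
\[
   \lambda\,\vol=\tr\bar\gamma=\overline{\tr\gamma}=0 .
\]
Hence $\bar\gamma=0$. This means that each $\gamma(e_i)$ lies in the ideal of
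$\Lambda V$ generated by $L$, and that ideal is killed by
$\varphi_A(s^k)\in\Lambda^kL$.
\end{proof}

In particular the $z_{s,s'}$ are sections of $F$. Next we look at their values.

\begin{prop}\label{generate}
For every $x\in C$ the values $z_{s,s'}(e_x)$ span $F_x$. Here $s,s'$ runs through
the bases of $U_A$ for all pencils $A$.
\end{prop}

\begin{proof}
Let $\beta\in F_x$. Choose $v\in V$ with $e_x(v)=1$ and put $\alpha=v\wedge\beta$.
Then $\iota_{e_x}\alpha=\beta$, and $\alpha\wedge\omega_{A,x}=0$ for all $A$. By
Proposition \ref{decomposition}(c) we can write $\alpha=\sum_A\varphi_A(f_A)$, and
by (a) and (b) each $f_A$ is divisible by $s_{A,x}$.

The powers $s^{k-1}$ with $s\in U_A$ not proportional to $s_{A,x}$ span
$\Sym^{k-1}U_A$. So $\alpha$ is a linear combination of elements
$\varphi_A(s^{k-1}s_{A,x})$ with such $s$. By \eqref{value}, $\beta$ is a linear
combination of the corresponding values $z_{s,s_{A,x}}(e_x)$.
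\end{proof}

\section{Syzygies of $C$}

\begin{thm}\label{main}
Let $C$ be a Petri curve of genus $2k\ge4$. Then $V_{k-2}$ has a basis of
$\binom{2k-1}{k-2}$ scrollar syzygies, each coming from a pencil of degree $k+1$.
\end{thm}

\begin{proof}
Let $r=\rank F=\binom{2k-1}{k-2}$ and fix $x\in C$. By Proposition \ref{generate}
there are sections $z_1,\dots,z_r$ of the form $z_{s,s'}$ whose values at $x$ are a
basis of $F_x$. The determinant of
\[
   (z_1,\dots,z_r)\colon\sO_C^{\oplus r}\to F
\]
is a nonzero section of a line bundle of degree $0$, so it has no zeros. The map
is therefore an isomorphism, and $z_1,\dots,z_r$ is a basis of $H^0(F)$.

The $z_i$ lie in $Z_{k-2}$, and $Z_{k-2}\subset H^0(F)$ by Proposition
\ref{sections}. So they are a basis of $Z_{k-2}$. By Lemmas \ref{koszul} and
\ref{scrollar}, the $\partial z_i$ are scrollar and form a basis of $V_{k-2}$.
\end{proof}

The main theorem of \cite{vB} is a special case.

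\begin{cor}
Let $S\subset\PP^{2k}$ be a $K3$ surface whose Picard group is generated by the
hyperplane class, and $C$ a general hyperplane section. Then the scrollar
$(k-2)$-nd syzygies of $C$ lie in no hyperplane of $V_{k-2}$.
\end{cor}

\begin{proof}
Lazarsfeld's theorem \cite{Lazarsfeld} says that if $C_0$ is a smooth connected
curve on a $K3$ surface and all members of $|C_0|$ are reduced and irreducible,
then the general member is a Petri curve. This hypothesis holds because the
hyperplane class generates the Picard group. So Theorem \ref{main} applies to $C$.
\end{proof}

We also recover Green's conjecture for general curves of even genus \cite{V1}.

\begin{cor}\label{green}
A Petri curve of genus $2k\ge4$ has $V_{k-1}=0$.
\end{cor}

\begin{proof}
$Q$ has slope $2k=g$, so $\chi(Q)=\rank Q=\rank F+N$. By Lemma \ref{koszul} and
Theorem \ref{main} we have $h^0(Q)=\binom{2k}{k}+\rank F$. Serre duality gives
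\[
   h^0(\Lambda^kM\otimes K)=h^1(Q)=\binom{2k}{k}-N=\binom{2k}{k+1}
   =\dim\Lambda^{k+1}V .
\]
Now apply Lemma \ref{koszul} with $p=k-1$.
\end{proof}

\end{document}
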